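\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\NP}{{\sf NP}}
\newcommand{\DSP}{{\sc Directed $k$-Disjoint Shortest Paths}}

\title{On Detecting $k$ Disjoint Shortest Paths in Digraphs for Fixed $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \DSP\ problem we are given a digraph with positive arc lengths and $k$ pairs of vertices, and we must decide whether the pairs can be joined by pairwise vertex-disjoint shortest paths. The question of its complexity for fixed~$k$ goes back to Eilam-Tzoreff~(1998). Polynomial-time algorithms are known for $k=2$ and for the undirected version, whereas the directed version remained open for every $k\geq 3$, even for unit lengths. We give a polynomial-time algorithm for every fixed~$k$. It guesses a bounded number of vertices that cut a solution into groups of subpaths. Different groups can be rerouted independently, and each group can be found by a single sweep through the digraph. The result extends to arc-disjoint paths and, for integer lengths, to paths that exceed the distance between their ends by at most a constant.
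\end{abstract}

\section{Introduction}\label{s-intro}

Let $k\geq 1$ be a fixed integer. An instance of \DSP\ consists of a digraph $G$ with positive rational arc lengths and $k$ pairs of {\it terminals} $(s_1,t_1),\ldots,(s_k,t_k)$. The question is whether there is a {\it solution}, that is, a sequence $P_1,\ldots,P_k$ of pairwise vertex-disjoint paths such that each $P_i$ is a shortest path of $G$ from $s_i$ to~$t_i$. Without the condition on the lengths we obtain {\sc $k$-Disjoint Paths}, one of the basic problems of algorithmic graph theory.

For {\sc $k$-Disjoint Paths}, directions make a decisive difference. On undirected graphs the problem is polynomial-time solvable for every fixed~$k$~\cite{RS95}. On digraphs, Fortune, Hopcroft and Wyllie~\cite{FHW80} proved it \NP-complete already for $k=2$, although they gave a polynomial-time algorithm for every fixed $k$ if the digraph is acyclic. Eilam-Tzoreff~\cite{Ei98} introduced the version with shortest paths in 1998, for both graphs and digraphs, and raised the question of its complexity for fixed~$k$. We first survey the partial answers.

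\medskip
\noindent
{\bf Known Results.}
Eilam-Tzoreff~\cite{Ei98} showed that the problem is \NP-complete if $k$ is part of the input, and she solved the undirected case $k=2$. More than twenty years later, Lochet~\cite{Lo21} gave a polynomial-time algorithm for unweighted undirected graphs and every fixed~$k$, with an exponent that is doubly exponential in~$k$. Bentert, Nichterlein, Renken and Zschoche~\cite{BNRZ23} lowered the running time to $n^{O(k\cdot k!)}$. The undirected problem is {\sf W}[1]-hard with parameter~$k$ (see~\cite{BNRZ23}), and it reduces to the directed one by replacing each edge with two opposite arcs. So the exponent has to grow with $k$, unless ${\sf FPT}={\sf W}[1]$.

Much less is known for digraphs. B\'erczi and Kobayashi~\cite{BK17} gave a polynomial-time algorithm for $k=2$. They extended it to a fixed number of paths between two terminal pairs, and they also solved the problem on planar digraphs for every fixed~$k$. Faster algorithms for $k=2$ are due to Akmal, Vassilevska Williams and Wein~\cite{AVW24} for undirected graphs and acyclic digraphs, and to Choudhary, Kumar and Saggi~\cite{CKS25} for general digraphs. To the best of our knowledge, there was no $k\geq 3$ for which \DSP\ was known to be polynomial-time solvable or \NP-hard, even if all arcs have length~$1$; see also the discussion in~\cite{AVW24}.

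\medskip
\noindent
{\bf Our Results.}
We settle all the remaining values of $k$. In our running times, $n$ is the number of vertices, and we count arithmetic operations on numbers of polynomial bit size.

\begin{theorem}\label{t-main}
For every fixed $k\geq 1$, \DSP\ is polynomial-time solvable. More precisely, in time $n^{2^{2^{O(k)}}}$ we can find a solution or conclude that there is none.
\end{theorem}

\noindent
Our algorithm resembles in outline the method that Eagling-Vose, Martin, Paulusma and Trotignon~\cite{EMPT26} used for detecting small induced minors. They show that, after a bounded number of vertices of a model have been guessed, the remainder can be found either by a known algorithm for disjoint subgraphs or by a {\it shortest path detector}, a technique that originates in~\cite{CCLSV05}. In the second case the guessed vertices form a {\it frame}, and a replacement lemma guarantees that a path of the model can be exchanged for a shortest path between frame vertices without harming the rest of the model.

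In our setting the paths between frame vertices cannot be replaced one at a time, as two paths may compete for vertices along their whole length. We therefore replace them in groups, and we use a known algorithm for disjoint paths inside each group. We call a set of shortest paths {\it two-sided} if there are two potentials such that every path of the set is tight for one of them (see Section~\ref{s-pre}). In Section~\ref{s-two} we show how to find disjoint paths that form a two-sided set, by adapting the algorithm of B\'erczi and Kobayashi~\cite{BK17}. In Section~\ref{s-frames} we prove our main structural result: every solution has a frame of bounded size whose pieces fall into two-sided groups, such that replacements for different groups never meet. This yields Theorem~\ref{t-main}.

Cutting a solution into boundedly many pieces that either cannot meet or can be found together is also the plan of the undirected algorithms~\cite{BNRZ23,Lo21}. Those algorithms use the fact that two shortest paths through the same two vertices cover the same distance between them, which fails in digraphs. Our substitute is a cyclic exchange argument combined with a piercing theorem for unions of intervals.

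In Section~\ref{s-variants} we derive three consequences. The last one is a directed version of a result of Lochet~\cite{Lo21}.

\begin{theorem}\label{t-variants}
For all fixed integers $k\geq 1$ and $e\geq 0$, each of the following variants of \DSP\ is polynomial-time solvable:
\begin{itemize}
\item [(i)] the paths only need to be arc-disjoint;
\item [(ii)] arcs may have zero or negative length, but every directed cycle has positive length;
\item [(iii)] the lengths are positive integers, and the length of each $P_i$ may exceed the distance from $s_i$ to $t_i$ by at most~$e$.
\end{itemize}
\end{theorem}

\section{Preliminaries}\label{s-pre}

Throughout, $G=(V,A)$ is a digraph on $n\geq 2$ vertices in which every arc $xy$ has a length $\ell(xy)>0$. Paths, walks and cycles are directed, a path may consist of one vertex, and {\it disjoint} means vertex-disjoint. We write $d(x,y)$ for the distance from $x$ to $y$ in $G$, with $d(x,y)=\infty$ if $y$ cannot be reached from~$x$. A {\it geodesic} is a path that is a shortest path between its ends. As lengths are positive, every walk of length $d(x,y)$ from $x$ to $y$ is a geodesic.

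Let $Q$ be a geodesic from $p$ to $q$. The {\it lens} of $Q$ is the set
\[
L(Q)=\{v\in V \mid d(p,v)+d(v,q)=d(p,q)\}
\]
of all vertices that lie on some geodesic from $p$ to $q$. If $Q'$ is a subpath of $Q$, then $L(Q')\subseteq L(Q)$. Two geodesics {\it interfere} if their lenses intersect. The {\it interference graph} of a set of geodesics has these geodesics as its vertices, two of them being adjacent if they interfere. The set is {\it linked} if its interference graph is connected.

A {\it potential} is a function $f\colon V\to\mathbb{R}$ with $f(y)-f(x)\leq \ell(xy)$ for every arc $xy$. It follows that $f(y)-f(x)\leq d(x,y)$ for all $x,y\in V$. An arc $xy$ is {\it $f$-tight} if $f(y)-f(x)=\ell(xy)$, and a walk is {\it $f$-tight} if all its arcs are. If some walk from $p$ to $q$ is $f$-tight, then $f(q)-f(p)=d(p,q)$, and so the $f$-tight walks from $p$ to $q$ are exactly the geodesics from $p$ to $q$.

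A set of geodesics is {\it two-sided} if there are potentials $f$ and $g$ such that each of its members is $f$-tight or $g$-tight. Any set of subpaths of members of a two-sided set is two-sided as well. Note that lenses, interference and two-sidedness depend only on the ends of the geodesics involved.

The following lemma is standard; it is a finite form of the cyclical monotonicity criterion from optimal transport. We include the short proof.

\begin{lemma}\label{l-potential}
Let $I$ be a finite set, and for $a\in I$ let $Q_a$ be a geodesic from $p_a$ to $q_a$. Given the ends of these geodesics, we can find in polynomial time a potential for which all of them are tight, if one exists. If none exists, then there are distinct $a_1,\ldots,a_r\in I$ such that, with $a_{r+1}=a_1$,
\[
\sum_{b=1}^{r} d(p_{a_b},q_{a_{b+1}})<\sum_{b=1}^{r} d(p_{a_b},q_{a_b}).
\]
In particular, every single geodesic is tight for some potential.
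\end{lemma}

\begin{proof}
Obtain $G'$ from $G$ by adding, for each $a\in I$, a new arc from $q_a$ to $p_a$ of length $-d(p_a,q_a)$. The potentials of $G'$ are exactly the potentials of $G$ for which every $Q_a$ is tight. The Bellman--Ford algorithm returns either a potential of $G'$ or a cycle of negative length, and in the latter case $G'$ has no potential. Such a cycle uses at least one new arc. Let $a_1,\ldots,a_r$ be the indices of its new arcs in cyclic order. The part of the cycle from $p_{a_b}$ to $q_{a_{b+1}}$ lies in $G$ and thus has length at least $d(p_{a_b},q_{a_{b+1}})$. This gives the inequality. The last statement follows, as the inequality cannot hold for $r=1$.
\end{proof}

\noindent
We also need three results from the literature. The first is the theorem of Erd\H{o}s and Szekeres~\cite{ES35}, which implies that every sequence of $t^2$ distinct numbers has a monotone subsequence of length~$t$. The other two are as follows.

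\begin{theorem}[\cite{FHW80}]\label{t-fhw}
Given an acyclic digraph on at most $n$ vertices and $r$ pairs of vertices, we can find in time $n^{O(r)}$ pairwise disjoint paths that join these pairs, or conclude that no such paths exist.
\end{theorem}

\begin{theorem}[\cite{Al98}]\label{t-alon}
Let ${\cal F}$ be a finite family of subsets of $\mathbb{R}$, each of which is a non-empty union of at most $m$ closed intervals. If ${\cal F}$ has no $\nu+1$ pairwise disjoint members, then some set of at most $2m^2\nu$ points meets every member of ${\cal F}$.
\end{theorem}

\section{Two-Sided Sets}\label{s-two}

In this section $f$ and $g$ are potentials and $\tau=f-g$. A {\it level} is a non-empty set of the form $\tau^{-1}(c)$. The next lemma shows that the paths of a two-sided set pass through the levels in order.

\begin{lemma}\label{l-monotone}
Let $xy$ be an arc.
\begin{itemize}
\item [(i)] If $xy$ is $f$-tight, then $\tau(x)\leq\tau(y)$. If $xy$ is $g$-tight, then $\tau(x)\geq \tau(y)$.
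\item [(ii)] If $xy$ is $f$-tight or $g$-tight and $\tau(x)=\tau(y)$, then $xy$ is both $f$-tight and $g$-tight, and $f(x)<f(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\tau(y)-\tau(x)=(f(y)-f(x))-(g(y)-g(x))$. Both terms on the right are at most $\ell(xy)$, with equality if and only if $xy$ is tight for the respective potential. Together with $\ell(xy)>0$, this gives both statements.
\end{proof}

\noindent
Our first application is a way of cutting all paths of a two-sided set simultaneously. We will need it in Section~\ref{s-frames}.

\begin{lemma}\label{l-cells}
For every $X\subseteq V$, there is a partition of $V$ into at most $4|X|+1$ sets, called \emph{cells}, such that the following holds for every cell $W$ and every path $Q$ that is $f$-tight or $g$-tight:
\begin{itemize}
\item [(i)] if both ends of $Q$ lie in $W$, then $L(Q)\subseteq W$;
\item [(ii)] the vertices of $Q$ in $W$, if any, form a subpath of $Q$, which we denote by $Q\cap W$;
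\item [(iii)] if $W\cap X\neq\emptyset$, then $Q$ has at most one vertex in $W$.
\end{itemize}
\end{lemma}

\begin{proof}
Removing the values $\tau(x)$ with $x\in X$ from $\mathbb{R}$ leaves at most $|X|+1$ open intervals. The preimage of each of them under $\tau$ is a cell. It remains to partition each level $U$ that meets $X$. The values $f(x)$ with $x\in U\cap X$ split $\mathbb{R}$ into at most $2|U\cap X|+1\leq 3|U\cap X|$ parts, namely these values themselves and the open intervals that remain. For each part, the vertices of $U$ that $f$ maps to it form a cell. We ignore empty cells. In total there are at most $4|X|+1$ cells.

By Lemma~\ref{l-monotone}, $\tau$ is monotone along every $f$-tight or $g$-tight path, and $f$ increases strictly along any subpath on which $\tau$ is constant. Hence such a path lies in $W$ whenever its ends do. Applying this to all geodesics with the same ends as $Q$ gives~(i), and applying it to the subpaths of $Q$ gives~(ii). If $W$ meets $X$, then both $\tau$ and $f$ are constant on $W$, which gives~(iii).
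\end{proof}

\noindent
Our second application is algorithmic. As in~\cite{BK17}, we follow the paths of one side backwards, and we treat each level as an acyclic instance.

\begin{theorem}\label{t-two}
Suppose we are given potentials $f$ and $g$, a set $X\subseteq V$, a partition of $\{1,\ldots,r\}$ into two possibly empty sets $I$ and $J$, and pairs $(p_1,q_1),\ldots,(p_r,q_r)$ of vertices outside $X$. In time $n^{O(r)}$ we can find pairwise disjoint paths $Q_1,\ldots,Q_r$ in $G-X$ such that each $Q_a$ goes from $p_a$ to $q_a$, is $f$-tight if $a\in I$ and is $g$-tight if $a\in J$, or conclude that no such paths exist.
\end{theorem}

\begin{proof}
Let $V_1,\ldots,V_h$ be the levels in increasing order of $\tau$, with the vertices of $X$ removed. Let $D_j$ be the digraph on $V_j$ formed by the arcs that are both $f$-tight and $g$-tight. It is acyclic, as $f$ increases along its arcs.

For $a\in I$, let $(u_a,w_a)=(p_a,q_a)$, and call a pair $(x,y)$ an {\it $a$-step} if $xy$ is an $f$-tight arc. For $a\in J$, let $(u_a,w_a)=(q_a,p_a)$, and call $(x,y)$ an {\it $a$-step} if $yx$ is a $g$-tight arc. So we seek disjoint sequences of $a$-steps from $u_a$ to $w_a$ that avoid $X$. By Lemma~\ref{l-monotone}-(i), no step leads to a lower level.

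For $1\leq j\leq h+1$, a {\it $j$-state} is a tuple $(x_1,\ldots,x_r)$ with entries in $V_j\cup\cdots\cup V_h\cup\{\bot\}$, where $\bot$ is a new symbol that marks a finished path. A $(j+1)$-state $(x_1',\ldots,x_r')$ is a {\it successor} of a $j$-state $(x_1,\ldots,x_r)$ if $x'_a=x_a$ whenever $x_a\notin V_j$, and if for the indices $a$ with $x_a\in V_j$ there are vertices $y_a\in V_j$ such that:
\begin{itemize}
\item for each such $a$, either $(y_a,x'_a)$ is an $a$-step, or $y_a=w_a$ and $x'_a=\bot$; and
\item $D_j$ contains pairwise disjoint paths, one for each such $a$, going from $x_a$ to $y_a$ if $a\in I$ and from $y_a$ to $x_a$ if $a\in J$.
\end{itemize}

We claim that the required paths exist if and only if a sequence of successors leads from the $1$-state $(u_1,\ldots,u_r)$ to the $(h+1)$-state $(\bot,\ldots,\bot)$. First suppose the paths exist. As the $a$-th entry of the $j$-state we take the first vertex of $Q_a$ in $V_j\cup\cdots\cup V_h$, reading $Q_a$ from $u_a$, or $\bot$ if there is no such vertex. By Lemma~\ref{l-monotone}, the vertices of $Q_a$ in $V_j$, if any, form a subpath of $Q_a$ that lies in $D_j$. Hence each of these states is a successor of the one before. Conversely, given a sequence of successors, we join the paths in the digraphs $D_j$ by the arcs that correspond to the steps. This yields paths with the correct ends and the correct tightness. They avoid $X$, and they are disjoint because they are disjoint in every level.

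There are $n^{O(r)}$ states. We test whether one state is a successor of another by trying all choices of the vertices $y_a$ and applying Theorem~\ref{t-fhw}. A search through the states then takes $n^{O(r)}$ time in total.
\end{proof}

\section{Frames}\label{s-frames}

To prove Theorem~\ref{t-main}, we first analyse the structure of a solution. Until we describe the algorithm, we fix a solution $P_1,\ldots,P_k$, and we set
\[
m=2k+1.
\]
A {\it segment} is a non-empty subpath of some $P_i$; so every segment is a geodesic. A {\it frame} is a set $X\subseteq V(P_1)\cup\cdots\cup V(P_k)$ that contains all terminals. The {\it $X$-pieces} are the maximal segments with no vertex in $X$. There are at most $|X|$ of them, since each one directly follows a vertex of $X$ on its path. An {\it $X$-group} is the vertex set of a connected component of the interference graph of the $X$-pieces. Our aim is a frame $X$ of bounded size for which every $X$-group is two-sided.

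The {\it vertex set} of a tuple or set of segments is the union of the vertex sets of its members. Two tuples or sets of segments are {\it disjoint} if their vertex sets are disjoint. We use Theorem~\ref{t-alon} in the following form.

\begin{lemma}\label{l-pierce}
Let ${\cal F}$ be a family of non-empty tuples or sets of at most $m$ segments. If ${\cal F}$ has no $\nu+1$ pairwise disjoint members, then some set of at most $2m^2\nu$ vertices of $P_1,\ldots,P_k$ meets the vertex set of every member of ${\cal F}$.
\end{lemma}

\begin{proof}
Number the vertices of $P_1,\ldots,P_k$ by consecutive integers, one path after the other. Each segment corresponds to a closed interval with integer ends, and two segments are disjoint if and only if their intervals are. Apply Theorem~\ref{t-alon} and round the points down.
\end{proof}

\noindent
We begin with a frame in which every {\it small} set of pieces is two-sided. The proof rests on an exchange: if $r$ paths can be made shorter in total by permuting their ends cyclically, and this is possible at $r$ successive places, then performing all $r$ exchanges restores the original ends, which is absurd.

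\begin{lemma}\label{l-local}
There is a frame $Y$ of size at most $2^{2^{O(k)}}$ such that every set of at most $m$ $Y$-pieces is two-sided.
\end{lemma}

\begin{proof}
Call an $m$-tuple of segments, not necessarily distinct, {\it bad} if the set of its entries is not two-sided. Let $M=m^{m+1}$ and $\nu=k^mM^{2^{m-1}}$. We claim that there are no $\nu$ pairwise disjoint bad tuples.

Suppose there are. By the pigeonhole principle, we can select $M^{2^{m-1}}$ of them such that, for every $a\in\{1,\ldots,m\}$, their $a$-th entries all lie on the same path $P_{i(a)}$. These $a$-th entries are pairwise disjoint, so they are linearly ordered along $P_{i(a)}$. We list the tuples in the order of their first entries and apply the Erd\H{o}s--Szekeres theorem to each of the other $m-1$ coordinates in turn. This leaves a list of $M$ bad tuples and a partition $(I,J)$ of $\{1,\ldots,m\}$ such that the $a$-th entries appear on $P_{i(a)}$ in the order of the list if $a\in I$, and in the reverse order if $a\in J$.

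Consider a tuple of the list. As it is bad, there is no potential for which all its entries with index in $I$ are tight, or there is none for which all its entries with index in $J$ are tight. So it satisfies the inequality of Lemma~\ref{l-potential} for a sequence $(a_1,\ldots,a_r)$ of distinct indices that all lie in $I$ or all lie in $J$. There are at most $m^m$ such sequences, as each is determined by the word of length $m$ obtained by repeating its last term. Hence some sequence $(a_1,\ldots,a_r)$ occurs for at least $m\geq r$ tuples. We keep $r$ of these tuples and number them $1,\ldots,r$, in the order of the list if the sequence lies in $I$, and in the reverse order otherwise.

Let $p_b^w$ and $q_b^w$ be the first and last vertex of the $a_b$-th entry of tuple~$w$, where the subscript $b$ is taken modulo~$r$. By the choice of the sequence,
\begin{equation}\label{e-gain}
\sum_{b=1}^r d(p_b^w,q_{b+1}^w)<\sum_{b=1}^r d(p_b^w,q_b^w)\qquad\text{for } w=1,\ldots,r.
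\end{equation}
For each $b$, the vertices $p_b^1,q_b^1,p_b^2,q_b^2,\ldots,p_b^r,q_b^r$ appear in this order on the geodesic $P_{i(a_b)}$. Hence
\begin{equation}\label{e-straight}
d(p_b^1,q_b^r)=\sum_{w=1}^r d(p_b^w,q_b^w)+\sum_{w=1}^{r-1}d(q_b^w,p_b^{w+1}).
\end{equation}
On the other hand, the sequence $p_b^1,\,q_{b+1}^1,\,p_{b+1}^2,\,q_{b+2}^2,\ldots,p_{b+r-1}^r,\,q_{b+r}^r$ also ends in $q_b^r$. By the triangle inequality,
\[
d(p_b^1,q_b^r)\leq \sum_{w=1}^r d(p_{b+w-1}^w,q_{b+w}^w)+\sum_{w=1}^{r-1}d(q_{b+w}^w,p_{b+w}^{w+1}).
\]
We sum over $b$ and then use~\eqref{e-gain} and~\eqref{e-straight}. This gives
\[
\sum_{b=1}^r d(p_b^1,q_b^r)\leq \sum_{w=1}^r\sum_{b=1}^r d(p_b^w,q_{b+1}^w)+\sum_{w=1}^{r-1}\sum_{b=1}^r d(q_b^w,p_b^{w+1})<\sum_{b=1}^r d(p_b^1,q_b^r),
\]
a contradiction. (We did not need the paths $P_{i(a_1)},\ldots,P_{i(a_r)}$ to be distinct.) This proves the claim.

By Lemma~\ref{l-pierce}, some set of at most $2m^2\nu=2^{2^{O(k)}}$ vertices meets every bad tuple. Let $Y$ consist of these vertices and the terminals. Any non-empty set of at most $m$ $Y$-pieces can be written as an $m$-tuple by repeating a piece. This tuple avoids $Y$, so it is not bad.
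\end{proof}

\noindent
A $Y$-group may contain far more than $m$ pieces. We will therefore enlarge the frame until every group lies within fewer than $m$ $Y$-pieces.

For this we need a symmetric notion of closeness. We map the vertices to $\mathbb{R}^k$, as Bentert et al.~\cite{BNRZ23} do for undirected graphs. For each $i$, let $\pi_i$ be a potential for which $P_i$ is tight; it exists by Lemma~\ref{l-potential}. We define
\[
\rho(x,y)=\max_{1\leq j\leq k}|\pi_j(y)-\pi_j(x)|\qquad\text{and}\qquad \lambda_i=\pi_i+\sum_{j=1}^k(\pi_i-\pi_j).
\]
The function $\rho$ is symmetric and satisfies the triangle inequality. If $Q$ is a segment of $P_i$ from $p$ to $q$, then its {\it weight} is $\|Q\|=\lambda_i(q)-\lambda_i(p)$.

\begin{lemma}\label{l-metric}
Every segment has non-negative weight, and the following holds:
\begin{itemize}
\item [(i)] If $Q$ is a segment and $x,y\in L(Q)$, then $\rho(x,y)\leq\|Q\|$.
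\item [(ii)] If $Q_0,\ldots,Q_{t+1}$ are pairwise disjoint segments that appear in this order on some $P_i$, and $x\in L(Q_0)$ and $y\in L(Q_{t+1})$, then $\|Q_1\|+\cdots+\|Q_t\|<2k\,\rho(x,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose there is a $\pi_i$-tight walk from $u$ to $v$, and let $\delta_j=\pi_j(v)-\pi_j(u)$. Then $\delta_i=d(u,v)\geq 0$ and $\delta_j\leq\delta_i$ for all~$j$. So all terms of $\lambda_i(v)-\lambda_i(u)=\delta_i+\sum_{j\neq i}(\delta_i-\delta_j)$ are non-negative. Each of these $k$ terms is at most $2\rho(u,v)$, and $|\delta_j|\leq\max\{\delta_i,\delta_i-\delta_j\}$ for all $j$. Hence
\begin{equation}\label{e-compare}
d(u,v)\leq\rho(u,v)\leq\lambda_i(v)-\lambda_i(u)\leq 2k\,\rho(u,v).
\end{equation}
In particular, $\lambda_i$ increases strictly along $\pi_i$-tight arcs, so weights are non-negative.

For (i), let $Q$ be a segment of $P_i$ from $p$ to $q$. All geodesics from $p$ to $q$ are $\pi_i$-tight. So~\eqref{e-compare} gives $\rho(p,x)+\rho(x,q)\leq\|Q\|$, and the same holds for $y$. Therefore
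\[
2\rho(x,y)\leq\rho(x,p)+\rho(p,y)+\rho(x,q)+\rho(q,y)\leq 2\|Q\|.
\]

For (ii), follow a geodesic from $x$ to the last vertex of $Q_0$, then $P_i$ up to the first vertex of $Q_{t+1}$, and then a geodesic to $y$. This walk is $\pi_i$-tight. It contains $Q_1,\ldots,Q_t$ and at least one further arc. Hence $\|Q_1\|+\cdots+\|Q_t\|<\lambda_i(y)-\lambda_i(x)$, and we apply~\eqref{e-compare}.
\end{proof}

\noindent
Let $K$ be a set of pairwise disjoint segments. A {\it $K$-transversal} is a set of $|K|$ segments that consists of one subpath of each member of $K$. The next lemma explains our choice of~$m$.

\begin{lemma}\label{l-transversal}
For every set $K$ of $m$ pairwise disjoint segments, some set of $2^{O(k^2)}$ vertices of $P_1,\ldots,P_k$ meets the vertex set of every linked $K$-transversal.
\end{lemma}

\begin{proof}
Let ${\cal T}_0$ be a family of pairwise disjoint linked $K$-transversals. By Lemma~\ref{l-pierce}, it suffices to show that $|{\cal T}_0|\leq 2km+8k^3(5k)^{m-1}$.

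As $m=2k+1$, three members $R_1,R_2,R_3$ of $K$ lie on the same path, say in this order. Let $o$ be a vertex of $R_2$. For $t\geq 0$, let
\[
\beta_t=(5k)^t\,\|R_2\|\qquad\text{and}\qquad B_t=\{v\in V\mid \rho(o,v)\leq\beta_t\}.
\]
For $T\in{\cal T}_0$, the {\it depth} of a member of $T$ is its distance, in the interference graph of $T$, from the member that lies in $R_2$. All depths are at most $m-1$. We construct families ${\cal T}_0\supseteq{\cal T}_1\supseteq\cdots\supseteq{\cal T}_m$ with the following property:
\begin{itemize}
\item [$(*)$] for every $T\in{\cal T}_t$, the lens of each member of $T$ of depth at most $t$ meets $B_t$.
\end{itemize}
For $t=0$ this holds, as $L(R_2)\subseteq B_0$ by Lemma~\ref{l-metric}-(i).

Suppose we have constructed ${\cal T}_t$ for some $t<m$. Call a segment {\it $t$-near} if it belongs to a transversal in ${\cal T}_t$ and its lens meets $B_t$. The $t$-near segments are pairwise disjoint. For each path $P_i$ that contains a $t$-near segment, we discard the transversals that contain the first and the last $t$-near segment on $P_i$. Let ${\cal T}_{t+1}$ be the remaining family; so $|{\cal T}_{t+1}|\geq|{\cal T}_t|-2k$. Any two vertices $x,y\in B_t$ satisfy $\rho(x,y)\leq 2\beta_t$. Hence Lemma~\ref{l-metric}-(ii) yields:
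\begin{itemize}
\item [$(**)$] on each $P_i$, the $t$-near segments that belong to transversals in ${\cal T}_{t+1}$ have total weight at most $4k\beta_t$.
\end{itemize}
As $\beta_t+4k\beta_t\leq\beta_{t+1}$, Lemma~\ref{l-metric}-(i) shows that the lens of each of these segments is contained in $B_{t+1}$. By $(*)$, this applies to all members of depth at most $t$ of a transversal in ${\cal T}_{t+1}$. Every member of depth $t+1$ interferes with a member of depth $t$, so its lens meets $B_{t+1}$. Thus $(*)$ holds for $t+1$.

By $(*)$, all members of all transversals in ${\cal T}_{m-1}$ are $(m-1)$-near. So $(**)$ gives
\[
\sum_{T\in{\cal T}_m}\sum_{Q\in T}\|Q\|\leq 4k^2\beta_{m-1}.
\]
Now let $T\in{\cal T}_m$, and let $x$ and $y$ be vertices of its members in $R_1$ and $R_3$, respectively. We apply Lemma~\ref{l-metric}-(i) to each segment on a path between these two members in the interference graph of $T$, and find that $\rho(x,y)\leq\sum_{Q\in T}\|Q\|$. By Lemma~\ref{l-metric}-(ii), $\|R_2\|<2k\,\rho(x,y)$. Hence, if ${\cal T}_m\neq\emptyset$, then
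\[
|{\cal T}_m|\cdot\|R_2\|<8k^3\beta_{m-1}=8k^3(5k)^{m-1}\|R_2\|.
\]
As this inequality is strict, it implies that $\|R_2\|>0$ and $|{\cal T}_m|<8k^3(5k)^{m-1}$. Since $|{\cal T}_0|\leq|{\cal T}_m|+2km$, the lemma follows.
\end{proof}

\noindent
Lemma~\ref{l-transversal} alone does not confine a group to few $Y$-pieces, as a group could drift along the paths by returning to the same $Y$-piece many times. We stop this drift with the simultaneous cuts of Lemma~\ref{l-cells}. The result is our replacement lemma.

\begin{lemma}\label{l-frame}
There is a frame $X$ of size at most $2^{2^{O(k)}}$ such that every $X$-group is two-sided.
\end{lemma}

\begin{proof}
Let $Y$ be the frame from Lemma~\ref{l-local}, and let $N=|Y|$. For every set $K$ of at most $m$ $Y$-pieces, we fix potentials $f_K$ and $g_K$ which show that $K$ is two-sided. We construct frames
\[
Y\subseteq X_m\subseteq X_{m-1}\subseteq\cdots\subseteq X_1
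\]
and show that $X=X_1$ is as required.

We obtain $X_m$ from $Y$ by adding, for every set $K$ of $m$ $Y$-pieces, the vertices given by Lemma~\ref{l-transversal}. Now let $1\leq s<m$, and suppose $X_{s+1}$ is defined. For every set $K$ of $s$ $Y$-pieces, we apply Lemma~\ref{l-cells} to $f_K$, $g_K$ and $X_{s+1}$, and we call the resulting cells the {\it $K$-cells}. We obtain $X_s$ from $X_{s+1}$ by adding the first vertex of $R\cap W$ for every such set $K$, every $R\in K$ and every $K$-cell $W$ that meets $R$.

There are at most $N$ $Y$-pieces. So $|X_m|\leq N+N^m2^{O(k^2)}$, and
\[
|X_s|\leq|X_{s+1}|+sN^s(4|X_{s+1}|+1)\leq 6mN^m|X_{s+1}|.
\]
As $N\leq 2^{2^{O(k)}}$, it follows that $|X_1|\leq(6mN^m)^m|X_m|\leq 2^{2^{O(k)}}$.

\medskip
\noindent
{\bf Claim.} {\it Let $1\leq s<m$, let $K$ be a set of $s$ $Y$-pieces, and let $Q$ be an $X_s$-piece that lies in some $R\in K$. Then $L(Q)$ is contained in a single $K$-cell $W$, and $R\cap W$ is contained in a single $X_{s+1}$-piece.}

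\medskip
\noindent
Indeed, if two consecutive vertices of $Q$ were in different $K$-cells, then by Lemma~\ref{l-cells}-(ii) the second one would be the first vertex of $R$ in its cell, and so it would belong to $X_s$. Hence $Q$ lies in one $K$-cell $W$, and $L(Q)\subseteq W$ by Lemma~\ref{l-cells}-(i). The segment $R\cap W$ has at least two vertices, as it contains both a vertex of $X_s$ and the piece $Q$. By Lemma~\ref{l-cells}-(iii), $W$ does not meet $X_{s+1}$. So $R\cap W$ lies in a single $X_{s+1}$-piece, which proves the claim.

\medskip
Let $C_1$ be an $X_1$-group. Every $X_s$-piece lies in a unique $X_{s+1}$-piece, and interfering $X_s$-pieces lie in equal or interfering $X_{s+1}$-pieces. Hence, for $s=1,\ldots,m-1$, we can define $C_{s+1}$ as the $X_{s+1}$-group whose pieces contain those of $C_s$.

Choose $s\in\{1,\ldots,m\}$ as large as possible such that $C_s$ contains a linked $K$-transversal $T$ for some set $K$ of $s$ $Y$-pieces. Such an $s$ exists, as any single piece of $C_1$ is suitable for $s=1$. By the definition of $X_m$, we have $s<m$. We will show that every piece of $C_s$ lies in a member of $K$.

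By the claim, the lens of each member of $T$ lies in one $K$-cell. As $T$ is linked and the $K$-cells are disjoint, this is the same cell $W$ for all members of $T$. For $R\in K$, let $R^+$ be the $X_{s+1}$-piece that contains $R\cap W$; it exists by the claim. Then $R^+$ contains the member of $T$ that lies in $R$. Consequently, $T^+=\{R^+\mid R\in K\}$ is a linked $K$-transversal contained in $C_{s+1}$.

Call an $X_s$-piece {\it confined} if it lies in $R\cap W$ for some $R\in K$. The members of $T$ are confined. Let $Q$ be a confined piece, say in $R\cap W$, and let $Q'$ be an $X_s$-piece that interferes with $Q$. Let $R'$ be the $Y$-piece that contains $Q'$.

First suppose that $R'\notin K$. The $X_{s+1}$-piece that contains $Q'$ interferes with $R^+$. Adding it to $T^+$ gives a linked $(K\cup\{R'\})$-transversal contained in $C_{s+1}$, contradicting the choice of $s$. Hence $R'\in K$. By the claim, $L(Q')$ lies in a single $K$-cell. As $L(Q')$ meets $L(Q)\subseteq W$, this cell is $W$. So $Q'$ is confined as well.

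Since $C_s$ is linked, all its pieces are confined. Therefore every piece of $C_1$ is a subpath of a member of the two-sided set $K$. We conclude that $C_1$ is two-sided.
\end{proof}

\noindent
With Lemma~\ref{l-frame} at hand, the algorithm only has to guess the frame and reroute each group.

\begin{proof}[Proof of Theorem~\ref{t-main}]
Let $c=2^{2^{O(k)}}$ be the bound on the size of the frame in Lemma~\ref{l-frame}; the proofs above give it explicitly in terms of $k$. We compute all distances in $G$, and we answer no if $d(s_i,t_i)=\infty$ for some $i$.

We branch over all $n^{O(c)}$ ways of making the following guess. For each $i$ we guess a sequence of vertices that starts in $s_i$ and ends in $t_i$, such that the $k$ sequences have at most $c$ terms in total and no vertex occurs twice. Let $X$ be the set of these vertices. For every two consecutive terms $x,x'$ of a sequence, we guess either an arc $xx'$, or a pair $(p,q)$ of vertices outside $X$, possibly with $p=q$, together with arcs $xp$ and $qx'$. We keep the guess only if, for each $i$, the lengths of the guessed arcs and the distances $d(p,q)$ of the guessed pairs of the $i$-th sequence add up to $d(s_i,t_i)$.

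Each guessed pair $(p,q)$ stands for a geodesic from $p$ to $q$, whose lens we can compute from $p$ and $q$. We divide the pairs into groups according to the connected components of the interference graph, and we process each group separately. We try all of the at most $2^c$ partitions of the group into two sets $I$ and $J$. For each, we use Lemma~\ref{l-potential} to look for potentials $f$ and $g$ of $G$ such that the geodesics for the pairs in $I$ are $f$-tight and those for the pairs in $J$ are $g$-tight. Once we find them, we apply Theorem~\ref{t-two} to $f$, $g$, $X$ and the pairs of the group. If for some group we find no potentials or no paths, then we move on to the next guess. Otherwise we join the paths found for all groups by the guessed arcs and return the $k$ resulting walks. If no guess succeeds, then we answer no. The total running time is $n^{O(c)}$.

Suppose the algorithm returns $k$ walks. The $i$-th walk goes from $s_i$ to $t_i$ and has length $d(s_i,t_i)$, so it is a geodesic. Each vertex of $X$ occurs in only one sequence, and the paths found by Theorem~\ref{t-two} avoid $X$. Two of these paths are disjoint by Theorem~\ref{t-two} if they belong to the same group. Otherwise they are disjoint because their lenses are. Hence the output is a solution.

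Conversely, suppose a solution exists, and let $X$ be its frame from Lemma~\ref{l-frame}. One of our guesses lists the vertices of $X$ in their order along the paths, together with the ends of the $X$-pieces and the connecting arcs. This guess is kept, and its groups correspond to the $X$-groups. These are two-sided, so we find potentials for each of them. Whichever partition and potentials we find, the $X$-pieces of the group are tight as required, because they are geodesics with the given ends. They are also pairwise disjoint and avoid $X$. So Theorem~\ref{t-two} returns paths for every group, and the algorithm returns a solution.
\end{proof}

\section{Variants}\label{s-variants}

Each part of Theorem~\ref{t-variants} follows from Theorem~\ref{t-main} by a standard reduction.

\begin{proof}[Proof of Theorem~\ref{t-variants}]
We start with (i). For each $i$, add new vertices $s_i'$ and $t_i'$ and arcs $s_i's_i$ and $t_it_i'$ of length~$1$. Let $G'$ be the line digraph of the resulting digraph: its vertices are the arcs, and it has an arc of length $\ell(yz)$ from each $xy$ to each $yz$. The walks from $s_i's_i$ to $t_it_i'$ in $G'$ correspond to the walks from $s_i$ to $t_i$ in $G$, and their lengths differ by~$1$. So geodesics correspond to geodesics. Moreover, they are disjoint in $G'$ if and only if they are arc-disjoint in $G$. We apply Theorem~\ref{t-main} to $G'$.

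For (ii), we scale the lengths to integers. Every cycle then has length at least~$1$ and at most $n$ arcs, so no cycle is negative with respect to $\ell-1/n$. The Bellman--Ford algorithm gives a function $h\colon V\to\mathbb{Q}$ with $h(y)-h(x)\leq\ell(xy)-1/n$ for every arc $xy$. The lengths $\ell'(xy)=\ell(xy)+h(x)-h(y)$ are positive. Passing from $\ell$ to $\ell'$ changes the length of every path from $s_i$ to $t_i$ by the same amount, so we can apply Theorem~\ref{t-main} to $\ell'$.

For (iii), let $P_i$ be a path from $s_i$ to $t_i$ of length at most $d(s_i,t_i)+e$. The {\it slack} of an arc $xy$ of $P_i$ is the non-negative integer $\ell(xy)+d(s_i,x)-d(s_i,y)$. The slacks add up to at most $e$. So at most $e$ arcs of $P_i$ have positive slack, and deleting them splits $P_i$ into at most $e+1$ geodesics. For each $i$ we guess these arcs and their order, which determines the ends of the geodesics. We check that the lengths of the guessed arcs and the distances between these ends add up to at most $d(s_i,t_i)+e$. It remains to apply Theorem~\ref{t-main} to the at most $k(e+1)$ pairs of ends. Any solution for these pairs, joined by the guessed arcs, gives the required paths.
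\end{proof}

\noindent
The condition on cycles in Theorem~\ref{t-variants}-(ii) cannot be relaxed to allow cycles of length~$0$, unless ${\sf P}=\NP$. If all arcs have length~$0$, then every path is a shortest path, and the problem is \NP-complete for $k=2$~\cite{FHW80}.

\section{Conclusions}\label{s-con}

We proved that \DSP\ is polynomial-time solvable for every fixed~$k$, for vertex-disjoint and for arc-disjoint paths. This answers the question of Eilam-Tzoreff~\cite{Ei98} for digraphs. Our proof leaves two natural questions.

First, we made no attempt to optimise the exponent. It is doubly exponential in $k$ only because of the repeated use of the Erd\H{o}s--Szekeres theorem in Lemma~\ref{l-local}. A bound of $2^{k^{O(1)}}$ in that lemma would give a running time of $n^{2^{k^{O(1)}}}$. Can the running time $n^{O(k\cdot k!)}$ for undirected graphs~\cite{BNRZ23} be matched for digraphs, or can the exponent even be made polynomial in $k$?

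Second, our algorithm relies on the fact that two paths are in conflict only if they share a vertex. For detecting induced minors one needs paths with no edges between them~\cite{EMPT26}, and an edge may well join two different cells of Lemma~\ref{l-cells}. Is there a version of Lemma~\ref{l-frame} for unweighted undirected graphs that allows us to find $k$ mutually induced shortest paths?

\end{document}
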